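\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\gen}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Equations twisted by an automorphism of infinite order]{Equations twisted by an automorphism of infinite order in free and hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

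\begin{abstract}
Makanin asked whether equations over a free group remain decidable when automorphisms may be applied to the variables. A positive answer is known if these automorphisms generate a finite group of outer automorphisms. We prove decidability for the powers of one arbitrary automorphism $\phi$, and we do so over every torsion-free hyperbolic group $\Gamma$. The exponents of $\phi$ may be unknown as well. The set of all exponents for which a system is solvable is defined by a computable existential formula of Presburger arithmetic with divisibility.

The result follows from a theorem on the mapping torus $\Gamma\rtimes_\phi\Z$. For every system of equations over this group, the image of the solution set under the projection to $\Z$ has an effective description of the same kind. In particular, equations with linear constraints on this projection are decidable in all (torsion-free hyperbolic)-by-$\Z$ groups.
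\end{abstract}

\maketitle

\section*{Introduction}

Let $\Gamma$ be a finitely generated group and let $\Phi$ be a finite set of automorphisms of $\Gamma$. The decision problem \textsc{TwistedEquation} asks whether a given finite system of equations
\[
\phi_1(x_1)\phi_2(x_2)\cdots\phi_r(x_r)=1
\]
has a solution in $\Gamma$. Here each $\phi_i$ belongs to the group generated by $\Phi$, and each $x_i$ is a constant, a variable, or the inverse of a variable.

Without automorphisms, the problem was solved for free groups by Makanin \cite{Mak} and for torsion-free hyperbolic groups by Rips and Sela \cite{RS}. In 1986 Makanin asked for an algorithm which solves twisted equations in a free group $F$ \cite[Problem 10.26(b)]{Kou}. Dahmani and Guirardel \cite{DG10} gave one under the assumption that $\Phi$ generates a \emph{finite} subgroup of $\Out(F)$. This case is closely tied to equations in virtually free groups, for which see also \cite{LS}. Diekert and Elder \cite{DE} then showed that for finite twisting groups the full solution set is an EDT0L language which can be specified in polynomial space.

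For automorphisms of infinite order, the algorithms we know from the literature treat equations of special shapes. Bogopolski, Martino, Maslakova and Ventura \cite{BMMV} solved the twisted conjugacy equation $u\phi(X)=Xv$ in free groups. Brinkmann \cite{Bri} showed how to decide whether $\phi^n(u)$ is equal, or conjugate, to $v$ for some $n$.

We solve arbitrary systems for one arbitrary automorphism. More precisely, \textsc{TwistedEquation} is decidable whenever $\Gamma$ is torsion-free hyperbolic and $\Phi$ generates a cyclic subgroup of $\Out(\Gamma)$. Moreover, the system may contain terms $\phi^n(X)$ in which both $n$ and $X$ are unknown, and we describe the set of all exponents that occur in solutions (Theorem~\ref{thm:main}). The description uses existential Presburger arithmetic with divisibility. Divisibility cannot be avoided: it is defined by a single twisted equation over the free group of rank two (Example~\ref{ex:div}).

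It is natural to pass to the mapping torus $G=\Gamma\rtimes_\phi\Z$, where $\phi$ becomes a conjugation. The variables must then be confined to the kernel of the projection $\chi\colon G\to\Z$. This kernel is not quasiconvex when $G$ is hyperbolic and $\Gamma\neq1$, so the constraints of \cite{DG10} do not apply even in that case. What we prove is that the image under $\chi$ of the solution set of any system over $G$ is effectively definable (Theorem~\ref{thm:torus}).

Constraints of this kind were introduced by Ciobanu and Garreta \cite{CG}. They proved undecidability for hyperbolic groups whose abelianisation has torsion-free rank at least two, and they left rank one open. Ciobanu, Gray and Levine \cite{CGL} obtained decidability for free-by-cyclic groups with nontrivial centre and virtually cyclic abelianisation. For the first hydra group, which is the mapping torus in Example~\ref{ex:div}, they proved undecidability with constraints in the abelianisation $\Z^2$, and they recorded the problem without constraints as open. Our theorem applies to this group, and their result shows that a second homomorphism to $\Z$ cannot be added to it.

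Several ideas in the proof come from elsewhere. We lift solutions to free groups and free products, as Rips and Sela \cite{RS} and Dahmani \cite{Dah} do. Transfer of equations through splittings goes back to Lohrey and S\'enizergues \cite{LS}. Changing the lengths of long periodic pieces according to a linear system is a classical device for word equations, used for instance in the block compression of \cite{Jez}. The fibre product in Section~\ref{sec:central} is used in \cite{CHR,CGL}. Trees of cylinders \cite{GL11} were applied to free-by-cyclic groups in \cite{AM}, and arithmetic with divisibility was applied to quadratic word equations in \cite{LM}.

We do not settle Makanin's problem for several independent automorphisms. We also do not treat inequations or torsion, and we give no complexity bound. Rational constraints are out of reach of the method. In a free group they can force words to be positive, so that the exponent sum becomes the length, and word equations with length constraints have recently been shown to be undecidable \cite{Len}.

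\section{Organization of the paper}

\subsection{The overall structure}
We call a group with a homomorphism to $\Z$ \emph{tame} if the images of solution sets are effectively definable. The precise definition is in Section~\ref{sec:prel}, and the main results are stated in Section~\ref{sec:main}.

The proof has two base cases and two closure properties. The base cases are free groups (Section~\ref{sec:free}) and certain central extensions of hyperbolic groups (Section~\ref{sec:central}). The closure properties concern acylindrical splittings (Section~\ref{sec:acyl}) and cyclic splittings of mapping tori, which need not be acylindrical (Section~\ref{sec:cyc}). In Section~\ref{sec:all} we use these to treat all polynomially growing automorphisms by induction on the rank. The general case then follows from relative hyperbolicity.

\subsection{Technical details}
The group $\Gamma$ and the automorphism $\phi$ are fixed, so an algorithm may contain a finite amount of information about them. Some auxiliary groups depend on the input system. For this reason Propositions~\ref{prop:free}, \ref{prop:central} and~\ref{prop:acyl} are proved uniformly.

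We assume familiarity with Bass--Serre theory and with hyperbolic groups. The main external tools are effective Makanin--Razborov diagrams \cite{KM}, equations in hyperbolic groups \cite{DG10}, the projections of \cite{BBFS}, canonical representatives \cite{Dah}, and the structure theory of automorphisms of hyperbolic groups. Each is stated where it is used.

\section{Preliminaries}\label{sec:prel}

We write $F(A)$ for the free group with basis $A$, and $[x,y]=xyx^{-1}y^{-1}$. The centralizer of $g$ in $G$ is $C_G(g)$.

\subsection{Presburger arithmetic with divisibility}
A subset of $\Z^k$ is \emph{definable} if it is defined by an existential formula over $(\Z;0,1,+,<,\mid\,)$, where $0\mid x$ means $x=0$. To \emph{compute} such a set means to compute a defining formula. Emptiness of definable sets is decidable by the theorem of Bel'tyukov \cite{Bel} and Lipshitz \cite{Lip}.

Definable relations are effectively closed under union, intersection, projection and composition, and they include all Presburger sets. The statement that $x$ lies in the ideal $(y_1,\dots,y_k)$ is definable, since it says that $x=x_1+\dots+x_k$ with $y_i\mid x_i$. Hence it is definable that two tuples have the same greatest common divisor.

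\subsection{Systems and their value sets}
A \emph{character} of a finitely generated group $G$ is a homomorphism $G\to\Z$. We identify it with its tuple of values on the generators. A \emph{marked group} $(G,\Xi)$ is a finitely presented torsion-free group together with a nonempty definable set of characters. We write $(G,\chi)$ if $\Xi=\{\chi\}$. Subgroups are marked by restriction.

A \emph{system} $\cS$ over $G$ is a finite conjunction of equations with constants in $G$ and of \emph{cyclic constraints} $X\in\gen w$, where $w\in G$ is a constant. If $X_1,\dots,X_k$ are its variables, then its \emph{value set} is
\[
\Val(\cS)=\{(\chi,\chi\sigma(X_1),\dots,\chi\sigma(X_k)) \mid \chi\in\Xi \text{ and } \sigma \text{ solves } \cS\}.
\]

\begin{definition}
A marked group is \emph{tame} if $\Val(\cS)$ is definable for every system $\cS$ and can be computed from $\cS$.
\end{definition}

Over a tame group, solvability of systems is decidable. Tameness is preserved when $\Xi$ is replaced by a nonempty definable subset.

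By adding variables we can make every system \emph{triangular}. This means that each equation is either a \emph{triangle} $XYZ=1$ in three variables or has the form $X=g$ with $g\in G$. The original value set is a projection of the new one.

\subsection{Mapping tori}
By a \emph{mapping torus} we mean a pair $(G,\chi)$, where $\chi\neq0$ is a character whose kernel $\Gamma$ is a torsion-free hyperbolic group. Thus $G\cong\Gamma\rtimes\Z$.

\begin{lemma}\label{lem:z}
Let $(G,\chi)$ be a mapping torus and let $\chi(u)\neq0$. There is a power $z=u^m$, with $m\geq1$, such that every element which commutes with a nontrivial power of $u$ commutes with $z$. The group $C_G(z)/\gen z$ is hyperbolic.
\end{lemma}

\begin{proof}
The groups $\Gamma\cap C_G(u^{k!})$ form an ascending chain of fixed subgroups of automorphisms of $\Gamma$. Such chains are stationary \cite{GL15}. Choose $z=u^m$ such that $\Gamma\cap C_G(z)$ is their union. Suppose that $g$ commutes with $u^k$, where $k\geq1$. Then $h=[g,z]$ lies in $\Gamma$ and commutes with $u^k$, hence with $z$. From $gzg^{-1}=hz$ we get $z^k=gz^kg^{-1}=h^kz^k$, and so $h=1$.

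Fixed subgroups of automorphisms of hyperbolic groups are quasiconvex \cite{Neu}. Thus $\Gamma\cap C_G(z)$ is hyperbolic, and it embeds with finite index in $C_G(z)/\gen z$.
\end{proof}

\section{Twisted equations}\label{sec:main}

\subsection{The initial setting}
Fix a torsion-free hyperbolic group $\Gamma$ and $\phi\in\Aut(\Gamma)$. Let $G=\Gamma\rtimes_\phi\gen t$, where $txt^{-1}=\phi(x)$. Let $\chi$ be the character with $\chi(\Gamma)=0$ and $\chi(t)=1$.

\begin{definition}
A \emph{twisted system} with unknown exponents $n_1,\dots,n_k$ is a finite conjunction of equations
\[
\phi^{\ell_1}(x_1)\cdots\phi^{\ell_r}(x_r)=1.
\]
Each $x_i$ is an element of $\Gamma$, a variable, or the inverse of a variable. Each $\ell_i$ is an affine form in $n_1,\dots,n_k$ with integer coefficients. The \emph{exponent set} consists of all $(n_1,\dots,n_k)\in\Z^k$ for which the system has a solution in $\Gamma$.
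\end{definition}

\begin{example}\label{ex:div}
Let $\Gamma=F(a,b)$, $\phi(a)=a$ and $\phi(b)=ba$. The equation
\[
X\,\phi^m(b)=b\,\phi^n(X)
\]
says that $Xt^m$ commutes with $bt^n$. The group $G$ is an HNN extension of $\gen{a,t}\cong\Z^2$ with $b^{-1}tb=at$. In its Bass--Serre tree, $bt^n$ has translation length one. The axis has trivial pointwise stabilizer because $\gen t\cap\gen{at}=1$. Hence $C_G(bt^n)=\gen{bt^n}$, and the equation is solvable if and only if $n$ divides $m$.
\end{example}

\subsection{The main result on twisted equations}

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a torsion-free hyperbolic group and $\phi\in\Aut(\Gamma)$. There is an algorithm which takes as input a twisted system and outputs an existential formula over $(\Z;0,1,+,<,\mid\,)$ defining its exponent set. In particular, it is decidable whether the system has a solution, also under additional linear equations, inequalities and divisibility conditions on the exponents.
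\end{theorem}

Inner automorphisms can be written with constants. So the case $k=0$ gives the following answer to Makanin's question.

\begin{corollary}
Let $\Gamma$ be a finitely generated free group, or any torsion-free hyperbolic group. If $\Phi$ generates a cyclic subgroup of $\Out(\Gamma)$, then \textsc{TwistedEquation} is decidable.
\end{corollary}

We derive Theorem~\ref{thm:main} from a statement about $G$.

\begin{theorem}\label{thm:torus}
There is an algorithm which takes as input a system $\cS$ over $(G,\chi)$, all of whose cyclic constraints have the form $X\in\gen t$, and computes $\Val(\cS)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:torus}]
Introduce variables $T_1,\dots,T_k\in\gen t$. For $\ell=c_0+\sum_ic_in_i$ let $T_\ell=t^{c_0}T_1^{c_1}\cdots T_k^{c_k}$, and replace $\phi^\ell(x)$ by $T_\ell xT_\ell^{-1}$. In the value set of the resulting system require $\chi(X)=0$ for all original variables $X$. Then project onto $(\chi(T_1),\dots,\chi(T_k))$.
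\end{proof}

\begin{corollary}
Systems of equations over $\Gamma\rtimes_\phi\Z$ with linear constraints on the numbers $\chi(X)$ are decidable. In particular, if the abelianisation of this group is infinite cyclic, then equations with abelianisation constraints in the sense of \cite{CG} are decidable.
\end{corollary}

The rest of the paper proves Theorem~\ref{thm:torus}.

\section{Free groups}\label{sec:free}

\begin{proposition}\label{prop:free}
The free group $F=F(A)$, marked with the set of all its characters, is tame. The algorithm is uniform in $A$.
\end{proposition}

It matters later that the character is not fixed, because the letters in $A$ will stand for unknown elements of another group.

\subsection{Vertex operations}
Consider a finite graph of groups. Its \emph{path group} is generated by the vertex groups $G_v$ and the oriented edges $e$. The relations are $\bar e=e^{-1}$ and $e^{-1}ce=c'$, where $c$ and $c'$ are the copies of an element of the edge group at the origin and at the terminus of $e$. The fundamental group is the subgroup of loops at a base vertex.

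An \emph{operation} at $v$ consists of $\alpha\in\Aut(G_v)$ and of elements $g_e\in G_v$, one for each edge $e$ with origin $v$ and nontrivial edge group, such that $\alpha(c)=g_ecg_e^{-1}$ on that edge group. Put $g_e=1$ for all other edges. The operation defines an automorphism of the path group. It is $\alpha$ on $G_v$, it is the identity on the other vertex groups, and it sends $e$ to $g_e\,e\,g_{\bar e}^{-1}$. This automorphism preserves the fundamental group.

A \emph{surface vertex} has a group with generators $x_i,y_i,u_j,c_j$ and the single relator
\begin{equation}\label{eq:rel}
[x_1,y_1]\cdots[x_g,y_g]\;u_1^2\cdots u_s^2\;c_1\cdots c_m,\qquad s\in\{0,1,2\}.
\end{equation}
It has exactly $m$ edges with nontrivial groups, and these groups are $\gen{c_1},\dots,\gen{c_m}$. We use the effective form of Makanin--Razborov diagrams, due to Kharlampovich and Myasnikov \cite{KM} and based on the work of Razborov \cite{Raz}. See also \cite{Sel}.

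\begin{theorem}[\cite{KM}]\label{thm:MR}
Let $\cS$ be a finite system of equations with variables $\mathcal X$ over a non-abelian free group $F$. One can compute finitely many sequences of $F$-homomorphisms between finitely presented groups
\[
(F*F(\mathcal X))/\langle\!\langle\cS\rangle\!\rangle\xrightarrow{\pi_0}L_0\xrightarrow{\pi_1}\cdots\xrightarrow{\pi_k}L_k=F*F(\mathcal Y),
\]
and for each $i<k$ a splitting of $L_i$ as a graph of groups and a finite list of operations, with the following properties.
\begin{enumerate}
\item Each vertex is a surface vertex, a finitely generated free abelian vertex, or a \emph{rigid} vertex. The listed operations at a rigid vertex have $\alpha=\mathrm{id}$. The base vertex is rigid and its group contains $F$.
\item Every solution has the form $h\pi_k\alpha_{k-1}\pi_{k-1}\cdots\alpha_0\pi_0$ for one of the sequences. Here $h\colon L_k\to F$ is an $F$-homomorphism. Each $\alpha_i$ is a product of listed operations, their inverses, and conjugations of free factors not containing $F$.
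\end{enumerate}
\end{theorem}

Conjugations of free factors do not change characters, so we ignore them. A \emph{state} at $v$ is a pair $(\xi,r)$, where $\xi$ is a character of $G_v$ and $r$ assigns an integer $r_e$ to each edge at $v$ with nontrivial group. An operation sends $(\xi,r)$ to $(\xi\alpha,(r_e+\xi(g_e))_e)$.

\subsection{Orbits at a surface vertex}

\begin{lemma}\label{lem:surface}
Every finite list of operations at a surface vertex lies in a group of operations whose orbit relation on states is definable and can be computed from the list.
\end{lemma}

\begin{proof}
We add operations of two kinds. For a fixed $i$, the automorphisms $x_i\mapsto x_iy_i$ and $y_i\mapsto y_ix_i$ fix $[x_i,y_i]$. The group they generate can replace $(\xi(x_i),\xi(y_i))$ by exactly the pairs with the same greatest common divisor. We call such a replacement a \emph{handle move}.

For the second kind, write \eqref{eq:rel} as a product $B_1\cdots B_n$ of \emph{blocks} $x_iy_ix_i^{-1}$, $y_i^{-1}$, $u_j^2$ and $c_j$. Blocks can be conjugated independently by substitutions. This is clear for $u_j^2$ and $c_j$. The substitution $x_i\mapsto hx_ih'^{-1}$, $y_i\mapsto h'y_ih'^{-1}$ conjugates the two blocks of a handle by $h$ and $h'$, respectively.

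For $p<q$ let $P=B_{p+1}\cdots B_{q-1}$ and $\gamma=B_pPB_qP^{-1}$. Conjugate $B_p$ by $\gamma^k$ and $B_q$ by $P^{-1}\gamma^kP$. This substitution fixes $P$ and $\gamma$, hence the relator, and its inverse is obtained by replacing $k$ with $-k$. So it is an operation. Likewise we may conjugate a single block $B_p$ by $B_p^k$. We call these operations, with arbitrary $k\in\Z$, \emph{twist moves}.

Twist moves preserve the numbers $b_p=\xi(B_p)$. To \emph{shift} a block by $j$ means, for the four kinds of blocks respectively, to add $j$ to $\xi(x_i)$, to subtract $j$ from $\xi(x_i)$, to do nothing, and to add $j$ to the corresponding entry of $r$. A twist move shifts two blocks by $k(b_p+b_q)$ or one block by $kb_p$. These are definable relations.

By using each twist move once we can shift the blocks by $Sb$, for any symmetric integer matrix $S$. If $b$ is primitive, choose $\lambda\in\Z^n$ with $\lambda^Tb=1$. For any $a\in\Z^n$ the matrix
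\[
S=a\lambda^T+\lambda a^T-(a^Tb)\lambda\lambda^T
\]
is symmetric and satisfies $Sb=a$. After scaling we obtain:
\begin{equation}\label{eq:shift}
\text{the blocks can be shifted independently by multiples of }\gcd(b_1,\dots,b_n).
\end{equation}

If $s=2$, we use a second decomposition into blocks as well. Put $x_0=u_1$ and $y_0=u_1u_2$. Then $u_1^2u_2^2=(x_0y_0x_0^{-1})\,y_0$, and these two blocks behave like the blocks of a handle. Statement \eqref{eq:shift} holds for this decomposition, too.

Join two states by an edge if they differ by a handle move, a twist move, a listed operation, or the inverse of one. This is a symmetric definable relation. Its connected components are the orbits of a group of operations containing the list. It suffices to compute a bound on their diameters.

Let $\xi(G_v)=d\Z$ with $d\geq0$. The following data are constant on an orbit: $d$, the numbers $\xi(c_j)$, the number $\xi(u_1\cdots u_s)=-\frac12\sum_j\xi(c_j)$, and $r$ modulo $d$. If $d=0$, the orbit is a point. Otherwise we reduce the state as follows.

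First make all $\xi(x_i)$ with $i\geq1$ zero by handle moves. Now the greatest common divisor $e$ of the $b_p$ in the first decomposition is $d$ or $2d$. Use \eqref{eq:shift} to move all entries of $r$ into $[0,2d)$ and to make $\xi(x_i)=e$ for $i\geq1$. Since $e$ divides $\xi(y_i)$, handle moves then give $(\xi(x_i),\xi(y_i))=(0,e)$. If $s\leq1$, an orbit contains at most $2^{m+1}$ states of this form.

If $s=2$, the number $\xi(x_0)$ remains. Let $e'$ be the greatest common divisor for the second decomposition. If $e'\neq0$, move $\xi(x_0)$ into $[0,e')$. For $g\geq1$ we have $e'\mid2d$, which leaves at most two values. For $g=0$, the number $e'=\gcd(\xi(y_0),\xi(c_1),\dots,\xi(c_m))$ is constant on the orbit. Take the abelianisation of $G_v$ modulo the $c_j$ and then modulo torsion. This kills $y_0$ and leaves the infinite cyclic group generated by $x_0$, on which every operation acts by $\pm1$. Hence $\xi(x_0)$ is constant on the orbit up to sign and modulo $e'$. Again at most two values remain.

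So every state is within a computable distance $D$ of a reduced state, and every orbit contains at most $2^{m+2}$ reduced states. On a shortest path, two states at distance at least $2D+1$ cannot be within distance $D$ of the same reduced state. Thus all diameters are at most $(2D+1)2^{m+2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:free}}
We may assume that $F$ is non-abelian, by adding letters of value $0$ and erasing them in solutions. If $w=w_0^k\neq1$ and $w_0$ is not a proper power, then $X\in\gen w$ is equivalent to $\exists Y\colon X=Y^k\wedge[Y,w]=1$. So we may assume that $\cS$ consists of equations, and we apply Theorem~\ref{thm:MR}.

At each vertex we choose a group of operations which contains the listed ones and has a computable orbit relation. At surface vertices we use Lemma~\ref{lem:surface}. At a rigid vertex each $g_e$ of a listed operation centralizes its edge group, so it is an operation by itself. The group generated by these fixes $\xi$ and adds to each $r_e$ arbitrary multiples of finitely many numbers $\xi(g_e)$.

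At an abelian vertex we take all operations. Write $G_v=P\oplus\Z^k$, where $P$ is the smallest direct summand containing the edge groups. The restriction of $\xi$ to $P$ and the ideal $\xi(G_v)$ are invariant, and each $r_e$ can be changed by an arbitrary element of $\xi(G_v)$. If $k=1$, the remaining value of $\xi$ is determined up to sign and modulo $\xi(P)$. If $k\geq2$, there is no further invariant. Indeed, if $\xi(P)=e\Z$, then the remaining values can be changed to $(h,0,\dots,0)$, then to $(h,e,0,\dots,0)$, and then to $(\gcd(h,e),0,\dots,0)$.

Let $M_i$ be the group of automorphisms of $L_i$ generated by the chosen operations. It fixes $F$. Extend a character of $L_i$ to the path group by giving value $0$ to the edges of a spanning tree. Operations at $v$ change its restriction to $G_v$, and they change the values of edges by amounts which depend on this restriction only. So different vertices act independently, and we can compute the orbit relation of $M_i$ on the characters of $L_i$.

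Every composition as in Theorem~\ref{thm:MR} with $\alpha_i\in M_i$ is a solution. The characters $\chi h$ of $L_k$ are exactly the $\xi$ with $\xi|_F=\chi$ and $\xi(\mathcal Y)\subseteq\chi(F)$, which is a definable condition. Starting from this set, we alternately pull back along $\pi_i$, which is a linear map, and apply the orbit relation of $M_{i-1}$. The union of the results over all sequences is $\Val(\cS)$. \qed

\section{Central extensions of hyperbolic groups}\label{sec:central}

\begin{proposition}\label{prop:central}
Let $(C,\chi)$ be a marked group with a central element $z$ such that $\chi(z)\neq0$ and $C/\gen z$ is hyperbolic. Then $(C,\chi)$ is tame. The algorithm is uniform in a presentation of $C$, in $z$ and in $\chi$.
\end{proposition}

The main step concerns hyperbolic groups which may have torsion.

\begin{lemma}\label{lem:semilinear}
Let $V$ be a hyperbolic group and $\eta\colon V\to\Z/N\Z$ a homomorphism, where $N\geq1$. Consider a triangular system over $V$ with cyclic constraints $X_j\in\gen{w_j}$ for $1\leq j\leq k$, where each $w_j$ has infinite order. Prescribe $\eta(X)$ for every variable $X$. Let $\cN$ be the set of all $(n_1,\dots,n_k)$ for which there is a solution with $X_j=w_j^{n_j}$. Then $\cN$ is a Presburger set, and it can be computed from a presentation of $V$ and the other data.
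\end{lemma}

\begin{proof}
\emph{Projections.} Choose pairwise non-conjugate maximal virtually cyclic subgroups $E_i$ such that each $w_j$ is conjugate into one of them. Call their left cosets \emph{lines}. Let $\bY$ consist of all lines and all one-point subsets of $V$. Nearest point projections between members of $\bY$ satisfy the axioms of \cite{BBF}. The constant in these axioms can be computed, because a hyperbolicity constant, the groups $E_i$ and their quasiconvexity constants can be computed (see \cite{Pap} and \cite[Section 2]{DG11}).

By \cite[Sections 2 and 4]{BBFS}, one can move these projections by an explicitly bounded amount to obtain $V$-equivariant nonempty sets $\pi_Y(X)\subseteq Y$, for $X\neq Y$, with the following properties. Here $d_Y(X,Z)=\diam(\pi_Y(X)\cup\pi_Y(Z))$, and $\theta$ is a computable constant.
\begin{enumerate}
\item $d_Y(X,X)\leq\theta$.
\item If $d_Y(X,Z)>\theta$, then $\pi_Z(X)=\pi_Z(Y)$.
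\item The set $\bY(X,Z)=\{Y\neq X,Z\mid d_Y(X,Z)>2\theta\}$ is finite. It is linearly ordered by
\[
Y<Y'\iff d_Y(X,Y')>\theta\iff d_{Y'}(Y,Z)>\theta.
\]
\end{enumerate}

\emph{Positions.} Each $E_i$ acts on $\Z$ by isometries with finite kernel. This gives each line an integer coordinate, well defined up to translation and sign. A choice of sign is an \emph{orientation}. The \emph{position} of a nonempty finite subset of a line is the sum of its least and its greatest coordinate. For an oriented line $Y$ and $p,q\in V$, let $m_Y(p,q)$ be the position of $\pi_Y(q)$ minus that of $\pi_Y(p)$. These numbers are $V$-invariant, change sign with the orientation, and satisfy $m_Y(p,q)+m_Y(q,r)=m_Y(p,r)$.

The element $w_j$ preserves a line $Y_j$, which we orient so that $w_j$ increases positions by some $t_j>0$. Choose an infinite cyclic normal subgroup in each $E_i$, and let $L\geq1$ be sufficiently divisible. For an oriented line $Y$, let $\tau_Y$ be the element of the corresponding conjugate of that subgroup which increases positions in $Y$ by $L$. We can compute $L$ such that $\eta(\tau_Y)=0$ for all $Y$, each $t_j$ divides $L$, and $\tau_{Y_j}=w_j^{L/t_j}$. We have $\tau_{gY}=g\tau_Yg^{-1}$, and reversing the orientation inverts $\tau_Y$.

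Compute $B$ such that $|m_Y(p,q)|\leq B$ in each of three cases:
\begin{itemize}
\item $Y\notin\bY(p,q)$;
\item $(p,q)=(1,g)$ for a constant $g$ of the system;
\item $(p,q)=(1,w_j^n)$ and $Y\neq Y_j$.
\end{itemize}
The last bound exists because the powers of $w_j$ stay at a fixed distance from $Y_j$, whose projection to $Y$ is bounded.

\emph{Deforming a solution.} Let $e\colon\Z\to\Z$ be an odd function which vanishes on $[-2B,2B]$. Define
\[
E(p,q)=\prod_{Y\in\bY(p,q)}\tau_Y^{\,e(m_Y(p,q))}\qquad\text{and}\qquad f(g)=E(1,g)\,g,
\]
with the factors in increasing order. The factors do not depend on orientations. The map $f$ preserves $\eta$ and fixes the constants of the system, and
\begin{equation}\label{eq:newexp}
f(w_j^n)=w_j^{\,n+e(nt_j)L/t_j}.
\end{equation}
Let $g_1g_2g_3=1$, and put $p_1=1$, $p_2=g_1$, $p_3=g_1g_2$. By equivariance,
\begin{equation}\label{eq:tri}
f(g_1)f(g_2)f(g_3)=E(p_1,p_2)E(p_2,p_3)E(p_3,p_1).
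\end{equation}
Call the three sets $\bY(p_i,p_j)$ the \emph{sides}. A line which belongs to only one side has $|m_Y|\leq2B$ there, so it contributes nothing. Let $A_i$ be the set of lines which belong to exactly the two sides at $p_i$.

Suppose that $Y<Y'$ in $\bY(p_1,p_2)$ and that $Y'\in\bY(p_1,p_3)$. By (2) we have $\pi_{Y'}(p_1)=\pi_{Y'}(Y)$. So $d_{Y'}(Y,p_2)$ and $d_{Y'}(Y,p_3)$ both exceed $\theta$, and (2) gives
\[
\pi_Y(p_2)=\pi_Y(Y')=\pi_Y(p_3).
\]
Thus $Y\in A_1$ and $m_Y(p_1,p_2)=m_Y(p_1,p_3)$. This and the symmetric statements have three consequences. First, $A_i$ is an initial segment of both sides starting at $p_i$, and by (3) it has the same order in both. Second, every line in $A_i$ except possibly the last has the same number $m_Y$ on these two sides. Third, at most one line belongs to all three sides.

Call the last lines of $A_1,A_2,A_3$ and the line in all three sides \emph{exceptional}. Suppose that each of these at most four lines satisfies
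\begin{equation}\label{eq:add}
e(m_Y(p_1,p_2))+e(m_Y(p_2,p_3))+e(m_Y(p_3,p_1))=0.
\end{equation}
Then $E(p_i,p_j)=a_i\tau^{k_{ij}}a_j^{-1}$, where $a_i$ is the contribution of $A_i$, the element $\tau$ belongs to the line in all three sides (if there is one), and $k_{12}+k_{23}+k_{31}=0$. So the product \eqref{eq:tri} is trivial.

\emph{Choosing the function $e$.} Take a solution with exponents $(n_1,\dots,n_k)$. Form an integer vector $m$ whose first entries are $n_1t_1,\dots,n_kt_k$, followed by the three arguments of $e$ in \eqref{eq:add} for each exceptional line of each triangle. The length of $m$ is bounded in terms of the system. Let $\cP(m)$ be the set of all $m'\equiv m\pmod L$ which satisfy those equations of the forms
\[
m_a=\pm m_b,\qquad m_a+m_b+m_c=0,\qquad m_a=i\quad(|i|\leq2B)
\]
that hold for $m$.

For $m'\in\cP(m)$ put $e(\pm m_a)=\pm(m'_a-m_a)/L$, and put $e=0$ elsewhere. This function is well defined and odd, vanishes on $[-2B,2B]$, and satisfies \eqref{eq:add}. So $f$ turns the solution into another solution. By \eqref{eq:newexp} its exponents are $m'_j/t_j$. Hence the Presburger set
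\[
\{(m'_1/t_1,\dots,m'_k/t_k)\mid m'\in\cP(m)\}
\]
contains $(n_1,\dots,n_k)$ and is contained in $\cN$.

All sets of this form belong to a finite list which we can compute, and $\cN$ is a union of members of that list. Therefore each atom of the Boolean algebra generated by the list is contained in $\cN$ or disjoint from it. We find out which by testing one point of the atom. Such a test is a system of equations over $V$ in which variables are confined to cosets of the finite index subgroup $\ker\eta$. These cosets are quasi-isometrically embeddable rational sets, so the test is decidable, uniformly in $V$, by \cite{DG10}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:central}]
Let $N=|\chi(z)|$ and $V=C/\gen z$, and let $\eta\colon V\to\Z/N\Z$ be induced by $\chi$. The map $g\mapsto(\bar g,\chi(g))$ identifies $C$ with
\[
\{(v,i)\in V\times\Z\mid\eta(v)\equiv i \pmod N\}.
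\]
Write each cyclic constraint as $X_j=w_j^{n_j}$, and fix the residues of all $\chi(X)$ modulo $N$. The system then splits into a system over $V$ and a linear system over $\Z$, which have only the $n_j$ in common. If $\bar w_j$ has finite order, we fix $n_j$ modulo this order, and $\bar X_j$ becomes a constant. Now apply Lemma~\ref{lem:semilinear} and take the union over the finitely many choices.
\end{proof}

\section{Acylindrical splittings}\label{sec:acyl}

Let $(G,\Xi)$ be the fundamental group of a given finite graph of groups. Let $T$ be its Bass--Serre tree, with base vertex $o$. We call the splitting \emph{admissible} if all vertex groups are tame and one of the following holds:
\begin{itemize}
\item all edge groups are trivial;
\item $\Xi=\{\chi\}$, and every edge group is virtually $\Z$ or virtually $\Z^2$ and is not contained in $\ker\chi$.
\end{itemize}
In the second case every edge group is a finite union of sets $a\gen u\gen{u'}$ with $\chi(u)\neq0$ and $\chi(u')\neq0$.

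\subsection{Local systems}
Let $D_\rho=\{g\in G\mid d(o,go)\leq\rho\}$. A \emph{local system} is a system in which all variables range over $D_\rho$, for a given $\rho$, and in which $w$ is elliptic for every cyclic constraint $X\in\gen w$.

\begin{lemma}\label{lem:local}
For an admissible splitting, value sets of local systems can be computed.
\end{lemma}

\begin{proof}
The elements of $D_\rho$ are the loops $g_0e_1g_1\cdots e_kg_k$ in the path group with $k\leq\rho$. For each variable choose one of the finitely many underlying edge paths, and regard the $g_i$ as new variables over vertex groups. If $w=pw_0p^{-1}$ with $w_0$ in a vertex group, replace $X\in\gen w$ by $X=pYp^{-1}$, where $Y\in\gen{w_0}$ is a variable over that vertex group.

By the normal form theorem, a loop $g_0e_1\cdots e_kg_k$ with $k>0$ is trivial if and only if for some $i$ the following holds: $e_{i+1}=\bar e_i$, the element $g_i$ lies in the edge group, and the shorter loop obtained by replacing $e_ig_ie_{i+1}$ with the corresponding element $g'$ of the neighbouring vertex group is trivial. The relation between $g_i$ and $g'$ is a finite disjunction of conditions
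\[
g_i=aYZ,\qquad g'=a'Y'Z',\qquad \chi(Y)=\chi(Y'),\qquad\chi(Z)=\chi(Z').
\]
Here $Y\in\gen u$ and $Z\in\gen{u'}$, and $a',Y',Z'$ refer to the other copy of the edge group. For a trivial edge group the condition is simply $g_i=1$ and $g'=1$.

After finitely many steps we obtain a finite disjunction of cases. Each case consists of systems over the vertex groups and linear equations between their values. The vertex groups are tame, and the values of the original variables are linear in the character and the new values. The lemma follows.
\end{proof}

In particular, we can compute reduced forms of elements of $G$. So we can decide whether a given element is elliptic, and we can find a fixed vertex or an edge on its axis.

\subsection{Templates}
The next two propositions are proved in the same way. For a triangular system $\cS$ over $G$ we compute a finite list of \emph{templates}. A template consists of a local system over $G$, a tame marked group $\widehat G$, a \emph{lifted system} over $\widehat G$ whose variables include those of $\cS$, and linear equations, called \emph{links}, between the coordinates of the two value sets. We verify two properties.
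\begin{itemize}
\item \emph{Soundness.} Take characters and solutions for the two systems which satisfy the links. Then there is a homomorphism $\widehat G\to G$, compatible with the characters, which maps the lifted solution to a solution of $\cS$.
\item \emph{Completeness.} For every $\chi\in\Xi$, every solution of $\cS$ arises in this way from some template.
\end{itemize}
Then $\Val(\cS)$ is obtained from the value sets of the local and the lifted systems by imposing the links, projecting, and taking a finite union.

\subsection{Lifting to a free group}
The splitting is \emph{acylindrical} if for some $\kappa\geq1$ all segments of length $\kappa$ in $T$ have trivial pointwise stabilizers. Free products are a special case.

\begin{proposition}\label{prop:acyl}
A marked group with an admissible acylindrical splitting is tame. The algorithm is uniform in the splitting, in $\kappa$, and in the algorithms for the vertex groups.
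\end{proposition}

\begin{proof}
Since $G$ is torsion-free, it acts freely on the unoriented segments of length $\kappa$. Fix a finite subtree which contains $o$ and maps onto the quotient graph. Choose an equivariant map $h$ from these segments to $G$ such that $h(I)^{-1}I$ always meets this subtree.

For $g\in G$ let $I_1,\dots,I_k$ be the subsegments of length $\kappa$ of $[o,go]$, in their natural order. Consider the sequence
\[
1,\ h(I_1),\ \dots,\ h(I_k),\ g.
\]
The quotients $x^{-1}y$ of consecutive terms $x,y$ lie in $D_\rho$ for a computable $\rho$. Let $\mathbb F$ be the group with generators $[d]$, for $d\in D_\rho$, and relations $[1]=1$ and $[d^{-1}]=[d]^{-1}$. It is free because $G$ has no elements of order two. Let $s(g)\in\mathbb F$ be the product of the letters given by the consecutive quotients. The natural map $\mathbb F\to G$ sends $s(g)$ to $g$, and $s(g^{-1})=s(g)^{-1}$. We record three properties.

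(a) If $g_1g_2g_3=1$, then $s(g_1)s(g_2)s(g_3)$ is conjugate to a word $r$ of length at most $3\kappa$. Indeed, the vertices $o$, $g_1o$, $g_1g_2o$ span a tripod. The subsegments inside one leg are common to two sides, and each side has at most $\kappa-1$ other subsegments. Hence $s(g_i)=\lambda_ic_i\lambda_{i+1}^{-1}$ with $|c_i|\leq\kappa$ and indices modulo $3$. The word $r$ is trivial in $G$.

(b) If $g$ is a constant, or a power of an elliptic constant $w$, then $s(g)$ is a word $c$ of computably bounded length.

(c) Let $w$ be a constant which is not elliptic. Along its axis the letters repeat periodically, because $h(wI)=wh(I)$. So for $n>\kappa$ and $\epsilon=\pm1$ we have $s(w^{\epsilon n})=\alpha\beta^{n-\kappa}\gamma$, where the words $\alpha,\beta,\gamma$ have computably bounded length. In $G$ they satisfy
\begin{equation}\label{eq:abc}
\alpha\beta\alpha^{-1}=w^\epsilon,\qquad\alpha\gamma=w^{\epsilon\kappa}.
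\end{equation}
The finitely many powers $w^n$ with $|n|\leq\kappa$ are treated as constants.

A template is given by a finite alphabet $A$ and by a choice of words $r$, $c$, or $\alpha,\beta,\gamma$ over $A^{\pm1}$, within these length bounds, for each condition of $\cS$. It also fixes the sign $\epsilon$ or the small exponent in (c). The alphabet $A$ consists of the letters in the chosen words and one letter for each generator of $G$. Up to renaming there are finitely many templates.

The local system has the letters of $A$ as variables, with $\rho$ enlarged so that $D_\rho$ contains the generators. It says that the generator letters equal the generators, that $r=1$, that $c=g$ or $c\in\gen w$, and that \eqref{eq:abc} holds. The group $\widehat G$ is $F(A)$ with all characters, which is tame by Proposition~\ref{prop:free}. The lifted system consists of the corresponding conditions
\[
XYZ=LrL^{-1},\qquad X=c,\qquad X=\alpha X'\gamma\ \wedge\ X'\in\gen\beta,
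\]
with fresh variables $L$ and $X'$. The links say that the character of $F(A)$ gives each letter the value which that letter has in the local solution.

A local solution is a homomorphism $F(A)\to G$, and it has the property required for soundness. For completeness, apply $s$ to a solution of $\cS$. Take as $A$ the basis elements of $\mathbb F$ that occur in the words from (a)--(c), together with the generator letters. Define $\mathbb F\to F(A)$ by fixing the former and by sending every other basis element $[d]$ to a word for $d$ in the generator letters. This gives a lifted solution whose image in $G$ is the given solution.
\end{proof}

\section{Cyclic splittings}\label{sec:cyc}

\begin{proposition}\label{prop:cyc}
Let $(G,\chi)$ be a mapping torus which is an amalgam or an HNN extension over $U=\gen u$, where $\chi(u)\neq0$. If the vertex groups are tame, then $(G,\chi)$ is tame.
\end{proposition}

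Here a power of $u$ may fix arbitrarily long segments, so the previous proof does not apply. We lift to a free product instead. One of its factors retains the elements that commute with powers of $u$.

Assume $\chi(u)>0$. Let $z=u^m$ be given by Lemma~\ref{lem:z}, and let $C=C_G(z)$. Let $e_0$ be an edge at $o$ with stabilizer $U$. Let $D$ be the set of all $d\in G$ such that $de_0$ shares a vertex with $e_0$. Then $U\subseteq D\subseteq D_2$, and $D$ generates $G$.

\subsection{Labels}
The \emph{class} of $d\in D\setminus U$ is $UdU\cup Ud^{-1}U$. A class is either contained in $C$ or disjoint from it. We need two facts.
\begin{itemize}
\item If $u^idu^j=d$, then $j=-i$, as we see by applying $\chi$. So $d$ commutes with $u^i$.
\item If $d^{-1}=u^idu^j$, then $(du^i)^2=u^{-j}$, and $j\neq0$ because $G$ is torsion-free. We call such a class \emph{inverting}. It lies in $C$.
\end{itemize}
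Hence, if $d\notin C$, every element of its class has a unique expression $u^id^{\pm1}u^j$.

Let $\widehat G$ be a group containing $U$. A \emph{labelling} is a map $D\to\widehat G$, $d\mapsto[d]$, such that
\[
[1]=1,\qquad[u^idu^j]=u^i[d]u^j,\qquad[d^{-1}]=[d]^{-1}.
\]
It extends to a map $s\colon G\to\widehat G$ as follows. For $g\in U$ put $s(g)=g$. Otherwise let $g_0e_0,\dots,g_ke_0$ be the edges of the geodesic from $e_0$ to $ge_0$, where $g_0=1$ and $g_k=g$. Put
\[
s(g)=[g_0^{-1}g_1]\cdots[g_{k-1}^{-1}g_k].
\]
This does not depend on the choice of the $g_i$. We have $s(g^{-1})=s(g)^{-1}$, and $s(gh)=s(g)s(h)$ whenever $ge_0$ lies on the geodesic from $e_0$ to $ghe_0$. In particular, $s(w^n)=s(w)^n$ if the axis of $w$ contains $e_0$.

Let $g_1g_2g_3=1$, and put $p_1=1$, $p_2=g_1$, $p_3=g_1g_2$. Consider the centre of the tripod spanned by the midpoints of the edges $p_ie_0$. If it is a vertex, let $h_ie_0$ be the edge at this vertex in the direction of $p_ie_0$. If it is the midpoint of an edge, let all $h_ie_0$ be that edge. With $c_i=h_i^{-1}h_{i+1}$ and $\lambda_i=s(p_i^{-1}h_i)$ we obtain
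\begin{equation}\label{eq:tripod}
c_i\in D,\qquad c_1c_2c_3=1,\qquad s(g_i)=\lambda_i[c_i]\lambda_{i+1}^{-1}.
\end{equation}

\subsection{The group to which we lift}
Let $\cS$ be a triangular system. We may assume that its equations $X=g$ have $g\in D$. After conjugation, we may also assume for each constraint $X\in\gen w$ that $w$ fixes an endpoint of $e_0$ or that its axis contains $e_0$. In the first case $\gen w\subseteq D$. Let $K\subseteq D$ be the finite set consisting of the constants $g$ and of the factors $g_{i-1}^{-1}g_i$ in the definition of $s(w)$ for the non-elliptic $w$.

Let $A_0$ be a finite generating set of $G$. A \emph{default labelling} has values in $C*F(A_0)$. It is given by $[d]=d$ for $d\in C$. In each class outside $C$, it labels one chosen representative by a word in $F(A_0)$ which represents it. We can compute the restriction to $K$ of a default labelling, since Lemma~\ref{lem:local} lets us decide whether two given elements lie in the same class. Fix such a labelling.

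Now take a solution of $\cS$. Let $y_1,\dots,y_N\in D$ be the elements $c_i$ from \eqref{eq:tripod} for all triangles, together with the values of the variables that have an elliptic cyclic constraint. The number $N$ depends only on $\cS$. Let $d_1,\dots,d_n$ represent the classes which contain some $y_j$ but do not meet $K$. We relabel these classes with new letters $\delta_i$.

If $d_i\notin C$, we add $\delta_i$ to $A_0$ as a free letter. Call the resulting alphabet $A$.

If $d_i\in C$, we choose the representative such that $d_i^2\in U$ when the class is inverting. Multiplying by a power of $z$, we also arrange that $0\leq\chi(d_i)<\chi(z)$. Let $a_i$ be the least positive integer with $[d_i,u^{a_i}]=1$. It divides $m$. In the inverting case $d_i^2=u^{b_i}$ with $b_i=2\chi(d_i)/\chi(u)$. This number is a multiple of $a_i$. It is an odd multiple, because otherwise $d_iu^{-b_i/2}$ would have order two. We adjoin $\delta_i$ to $C$ with the relations
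\begin{equation}\label{eq:type}
[\delta_i,u^{a_i}]=1,\qquad\text{and in the inverting case}\qquad\delta_i^2=u^{b_i}.
\end{equation}
Call the resulting group $C'$, and extend $\chi$ by $\chi(\delta_i)=\chi(d_i)$.

Each step is an HNN extension over $\gen{u^{a_i}}$, or an amalgam over this subgroup with an infinite cyclic group in which it has index two. So $C'$ is torsion-free and $z$ is central in it. The quotient $C'/\gen z$ is obtained from $C/\gen z$ by HNN extensions over finite subgroups and amalgams with finite groups, so it is hyperbolic. Thus $(C',\chi)$ is tame by Proposition~\ref{prop:central}. By Propositions~\ref{prop:free} and~\ref{prop:acyl}, the group
\[
\widehat G=C'*F(A),
\]
marked with all characters that extend $\chi$ on $C'$, is tame as well. Its algorithm can be computed from the data above.

By the two facts on classes and by \eqref{eq:type}, the rule $[u^jd_i^{\pm1}u^k]=u^j\delta_i^{\pm1}u^k$ is well defined. Together with the default labels on all other classes it gives a labelling $D\to\widehat G$.

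\subsection{Proof of Proposition~\ref{prop:cyc}}
A template fixes the following data.
\begin{itemize}
\item A number $n\leq N$, and for each $i\leq n$ whether $\delta_i$ is a free letter.
\item For every other $i$: a divisor $a_i$ of $m$, a value $\chi(\delta_i)\in[0,\chi(z))$, and whether the class is inverting. If it is, we require that $b_i=2\chi(\delta_i)/\chi(u)$ is an odd multiple of $a_i$.
\item For each $j\leq N$ an expression $y_j=P_jf_j^{\pm1}Q_j$, where $f_j$ is $1$, an element of $K$, or one of the symbols $d_i$.
\end{itemize}
There are finitely many templates, and each determines a tame group $\widehat G$ as above.

The local system has the variables $d_i$ and $P_j,Q_j\in\gen u$. It contains the relations \eqref{eq:type} with $d_i$ in place of $\delta_i$, the equations $c_1c_2c_3=1$ among the $y_j$, and the elliptic cyclic constraints on the $y_j$.

The lifted system has variables $\widehat P_j,\widehat Q_j\in\gen u$. Put $\widehat y_j=\widehat P_j[f_j]^{\pm1}\widehat Q_j$, where $[d_i]=\delta_i$. For a triangle $X_1X_2X_3=1$ the lifted system contains the three equations $X_i=L_i\widehat c_iL_{i+1}^{-1}$ with fresh variables $L_i$, where $\widehat c_i$ is the corresponding $\widehat y_j$. An equation $X=g$ becomes $X=[g]$. A constraint $X\in\gen w$ becomes $X=\widehat y_j$ if $w$ is elliptic, and $X\in\gen{s(w)}$ otherwise. Note that $s(w)$ is a known constant.

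The links say that $\widehat P_j$, $\widehat Q_j$ and $\delta_i$ have the same values as $P_j$, $Q_j$ and $d_i$, and that the letters in $A_0$ have their values under $\chi$.

For soundness, a local solution defines a homomorphism $\widehat G\to G$ which is the natural map on $C*F(A_0)$ and sends $\delta_i$ to $d_i$. By the links it is compatible with the characters. Since $\chi$ is injective on $U$, it sends $\widehat P_j$ to $P_j$ and $\widehat Q_j$ to $Q_j$, hence $\widehat y_j$ to $y_j$. So it maps a lifted solution to a solution of $\cS$.

For completeness, take the labelling constructed from a given solution and apply $s$ to that solution. By \eqref{eq:tripod} we obtain a lifted solution, and its image in $G$ is the given one. \qed

\section{Putting it all together}\label{sec:all}

Let $(G,\chi)$ be a mapping torus with kernel $\Gamma$. Let $\phi$ be conjugation by an element whose value generates $\chi(G)$. We call $G$ \emph{polynomial} if the length of every conjugacy class of $\Gamma$ grows at most polynomially under iteration of $\phi$. This property passes to every mapping torus contained in $G$ whose kernel is quasiconvex in $\Gamma$.

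\subsection{Polynomial growth: the one-ended case}

\begin{lemma}\label{lem:oneended}
A polynomial mapping torus with one-ended kernel is tame.
\end{lemma}

\begin{proof}
The canonical JSJ splitting of $\Gamma$ is invariant under $\phi$, and a power of $\phi$ acts as a conjugation on each of its non-surface vertex groups \cite{Bow,Lev}. Refine it at the surface vertices along the canonical reduction systems of the induced mapping classes. If $\Gamma$ is a closed surface group, use the reduction system of $\phi$ itself. There are no pseudo-Anosov pieces, by polynomial growth. We obtain a $G$-tree $T_0$ with finitely many $\Gamma$-orbits of edges and with infinite cyclic edge stabilizers in $\Gamma$. Each vertex stabilizer $\Gamma_v$ is centralized by an element of $G$ of nonzero value. If $T_0$ is a point, then Lemma~\ref{lem:z} and Proposition~\ref{prop:central} apply to $G$. So assume that it is not.

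Let $T_1$ be the tree of cylinders of $T_0$ for commensurability \cite{GL11}. It is a bipartite $G$-tree. Vertices $c$ of the first kind correspond to distinct maximal cyclic subgroups $\Gamma_c$. Vertices $v$ of the second kind are vertices of $T_0$ with non-cyclic $\Gamma_v$. The groups $G_c$ and all edge stabilizers in $G$ are virtually $\Z^2$, and $\chi$ does not vanish on them.

The centralizer of $\Gamma_v$ in $G$ meets $\Gamma$ trivially, so it is infinite cyclic. Let $z_v$ be its generator of positive value. It fixes every neighbour of $v$. If $c\neq c'$ are two neighbours of $v$, then $G_c\cap G_{c'}$ meets $\Gamma$ trivially and is therefore cyclic. Hence:
\begin{equation}\label{eq:two}
\text{if $g\neq1$ fixes two neighbours of $v$, then $\gen g\cap\gen{z_v}\neq1$.}
\end{equation}

Call edges at $v$ and at $v'$ equivalent if $\gen{z_v}\cap\gen{z_{v'}}\neq1$. A common power of $z_v$ and $z_{v'}$ fixes $[v,v']$. So by \eqref{eq:two} each equivalence class is a subtree. Distinct classes meet only in vertices of the first kind. Replace each class by a star whose leaves are its vertices of the first kind. This gives a $G$-tree $T$ with finitely many orbits of edges.

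The stabilizer of the class of $v$ consists of the elements that commute with a nontrivial power of $z_v$. It is tame by Lemma~\ref{lem:z} and Proposition~\ref{prop:central}. Each $G_c\cong\Z\rtimes\Z$ is tame by the same proposition. An edge stabilizer of $T$ lies between an edge stabilizer of $T_1$ and some $G_c$. So $T$ is admissible.

Every segment of length $5$ in $T$ contains a segment $c,B,c',B',c''$, where $B\neq B'$ are classes. Suppose that $g\neq1$ fixes it. Then $g$ fixes the paths $[c,c']\subseteq B$ and $[c',c'']\subseteq B'$ in $T_1$. By \eqref{eq:two} this gives $B=B'$, a contradiction. So $T$ is acylindrical, and Proposition~\ref{prop:acyl} applies.
\end{proof}

\subsection{Polynomial growth: the induction}

\begin{proposition}\label{prop:poly}
Every polynomial mapping torus is tame.
\end{proposition}

\begin{proof}
We use induction on the rank of $\Gamma$. If $\Gamma$ is trivial or infinite cyclic, then Proposition~\ref{prop:central} applies. If it is one-ended, we use Lemma~\ref{lem:oneended}. Otherwise $\Gamma$ is a nontrivial free product.

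Represent $\phi$ by a relative train track map on a minimal $\Gamma$-tree with trivial edge stabilizers. Such maps exist by \cite{BH} for free groups and by \cite{CT,FM} for free products. An exponentially growing stratum would give an exponentially growing conjugacy class. So the transition matrix of the top stratum is a permutation matrix. Collapse all lower strata. The induced map on the resulting nontrivial tree sends edges to edges and permutes the edge orbits. Since $\Gamma$ acts freely on edges, it is bijective on edges, and hence it is an automorphism of the tree. Thus the action of $\Gamma$ extends to $G$.

Subdivide to remove inversions, and collapse all $G$-orbits of edges but one. An edge stabilizer in $G$ meets $\Gamma$ trivially. It has nonzero image under $\chi$, because there are finitely many $\Gamma$-orbits of edges. So it is $\gen u$ with $\chi(u)\neq0$. The vertex groups are polynomial mapping tori whose kernels are proper free factors of $\Gamma$. They are tame by induction, and Proposition~\ref{prop:cyc} applies.
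\end{proof}

\subsection{Proof of Theorem~\ref{thm:torus}}
By Dahmani and Krishna \cite{DK}, the group $G=\Gamma\rtimes_\phi\gen t$ is hyperbolic relative to finitely many subgroups $P_1,\dots,P_q$, which are the mapping tori of the maximal polynomially growing subgroups of $\Gamma$. These subgroups of $\Gamma$ are quasiconvex. So each $P_i$ is tame by Proposition~\ref{prop:poly}. If $G$ is itself polynomial, we are done.

Otherwise let $A$ be a finite generating set of $G$, and put
\[
\widetilde G=F(A)*P_1*\cdots*P_q.
\]
Pull $\chi$ back along the natural map $\widetilde G\to G$. By Propositions~\ref{prop:free} and~\ref{prop:acyl}, the group $\widetilde G$ is tame. Let $|\cdot|$ denote word length with respect to $A\cup P_1\cup\dots\cup P_q$, both in $G$ and in $\widetilde G$. We use two facts on torsion-free relatively hyperbolic groups.

The first follows from the canonical representatives of \cite[Section 3]{Dah}, which extend those of \cite{RS}. From a number $n$ one can compute $\kappa$ such that for any finite set of elements of $G$, and any $n$ relations $g_1g_2g_3=1$ among them, there are lifts $\widetilde g\in\widetilde G$ with two properties. We have $|\widetilde g|\leq\kappa(1+|g|)$, and for each relation the product $\widetilde g_1\widetilde g_2\widetilde g_3$ is conjugate to an element of length at most $\kappa$.

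The second is the linear relative isoperimetric inequality \cite{Osi}. There are a constant $c$ and a finite subset $R$ of the kernel of $\widetilde G\to G$, with $1\in R$, such that every element of this kernel of length at most $\ell$ is a product of $c\ell$ conjugates of elements of $R$.

Let $\cS$ be triangular. If $t$ is not conjugate into any $P_i$, then $C_G(t)$ is infinite cyclic. It equals $\gen t$ because $\chi(t)=1$, so $X\in\gen t$ can be replaced by $[X,t]=1$. Otherwise fix $w\in P_i$ and $p\in\widetilde G$ such that $pwp^{-1}$ maps to $t$. In this case the powers of $t$ have bounded length. Fix also a lift $g'$ of each constant $g$.

To each condition of $\cS$ we associate a word over $\widetilde G$. For a triangle it is $XYZ$. For $X=g$ it is $Xg'^{-1}$. For $X\in\gen t$ it is $XpWp^{-1}$, with a fresh variable $W\in\gen w$. By the two facts we can compute a number $b$ such that every solution of $\cS$ has a lift for which each of these words is a product of $b$ conjugates of elements of $R$. This condition is a finite disjunction of systems over $\widetilde G$, with the conjugators as new variables. Conversely, every solution of one of these systems maps to a solution of $\cS$ with the same values.

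So $\Val(\cS)$ is a finite union of projections of value sets over the tame group $\widetilde G$, and we can compute it. This proves Theorem~\ref{thm:torus}, and with it Theorem~\ref{thm:main}. \qed

\end{document}
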